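\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{parag}{\topsep}{\topsep}{}{}{\bfseries}{}{ }{}
\theoremstyle{parag}
\newtheorem{pp}[theorem]{}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\del}{\partial}
\newcommand{\cT}{\mathcal T}

\title{Welding affine planes without corners:\\ commuting vector fields with no common zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Lima, commuting vector fields on a closed surface of nonzero Euler characteristic have a common zero. We show that this fails in every higher even dimension: each closed manifold of even dimension $n\geq4$ carries two commuting vector fields of class $C^{n-3}$ with no common zero. They are obtained by welding partial compactifications of the affine plane, using a solution of a Riccati equation in place of the corners.
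\end{abstract}

\tableofcontents

\section{Introduction}

The Poincar\'e--Hopf theorem forces every flow on a closed manifold of nonzero Euler characteristic to have a fixed point. In 1964, Lima~\cite{Lima} proved that on surfaces the same holds for every continuous action of $\RR^k$. Whether this remains true in higher dimensions is a long-standing question; see the introductions of~\cite{BS,ABS}. In this paper we answer it negatively, already for $k=2$, and in every finite class of differentiability.

The earlier results point in the opposite direction. Plante~\cite{Plante} extended Lima's theorem to connected nilpotent groups acting on surfaces. Molino and Turiel~\cite{MT} showed that a smooth action of $\RR^k$ on a closed $n$-manifold of nonzero Euler characteristic has an orbit of dimension less than $n/2$. Bonatti~\cite{Bonatti} proved that two commuting real analytic vector fields in dimension at most four have a common zero in any region where one of them has nonzero index. In particular, Lima's theorem holds for analytic actions of $\RR^2$ on 4-manifolds. The local statement is conjectured for $C^1$ vector fields in dimension three, and has been established under further hypotheses by Bonatti and Santiago~\cite{BS} and by Alvarez, Bonatti and Santiago~\cite{ABS}. To our knowledge, no counterexample was known in any dimension, even for continuous actions.

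Part of our construction resembles the welding construction of Gualtieri, Li, Pelayo and Ratiu~\cite{GLPR}; see also Zung and Minh~\cite{ZM}. There, manifolds with an action of $\RR^k$ are assembled from copies of affine space, each partially compactified according to a fan. For $k=2$, a ray of the fan adds a side at infinity, and a two-dimensional cone adds a corner. The corners are exactly the fixed points. We keep the sides, but close up the sectors between the rays in another way. In polar-type coordinates $(y,s)$ on a sector, translations have the form
\[
w(s)\,\del_y+\frac1y\,k(s)\,\del_s .
\]
They still commute if $(\del_y,1/y)$ is replaced by any vector field $Z$ and function $u$ satisfying $Zu=-u^2$. With two or more extra dimensions available, $Z$ can be chosen without zeros and $u$ can be made to fall to zero. The sector then ends without producing a fixed point.

To construct $Z$ and $u$ we combine two known devices. One is Wilson's plug~\cite{Wilson}. The other is a slowly shrinking wandering domain, in the tradition of Denjoy's example and its higher-dimensional versions~\cite{BGLT,McS}. The use of such examples inside a plug, at the price of finite differentiability, goes back to Schweitzer~\cite{Schweitzer}. Our main result, proved as Theorem~\ref{main}, is the following.

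\begin{theorem*}[Actions of $\RR^2$ without fixed points]
Every closed manifold of even dimension $n\geq4$ carries two commuting vector fields of class $C^{n-3}$ with no common zero.
\end{theorem*}

Thus $\RR^2$ acts without fixed points on $S^4$ and on $\CC P^2$ by $C^1$ diffeomorphisms, so that analyticity in Bonatti's theorem cannot be weakened to $C^1$. For each finite $r$ there is such an action of class $C^r$ on a sphere of even dimension. Since closed manifolds of odd dimension carry nowhere zero vector fields, surfaces are the only closed manifolds of positive dimension on which the topology forces a $C^1$ action of $\RR^2$ to have a fixed point. The local statement also fails in every dimension $n\geq4$ (Corollary~\ref{local}). We do not settle the $C^\infty$ case, the analytic case above dimension four, or the local conjecture in dimension three.

The paper is organized as follows. In Section~\ref{planes} we attach sides to the affine plane. In Section~\ref{plugs} we construct the pair $(Z,u)$ and give a first example. In Section~\ref{welding} we weld these pieces into blocks of index $\pm1$, and in Section~\ref{actions} we insert the blocks into an arbitrary manifold. The estimates are collected in the Appendix.

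\section{Notation and conventions}

\begin{enumerate}
\item \emph{Dimensions:} Throughout, $d\geq2$ is even, $n=d+2$ and $r=d-1$. Manifolds are smooth and may have corners, unless they are called closed. Smooth means $C^\infty$.

\item \emph{Actions:} An \emph{infinitesimal action} is a linear family $X_v$, $v\in\RR^2$, of commuting vector fields of class at least $C^1$. We write $X_1,X_2$ for the fields of the standard basis. A \emph{fixed point} is a common zero. The coordinates on $\RR^2$ are $z_1,z_2$, and the value of a covector $w$ on $v$ is written $w_v$.

\item \emph{The ball:} We put $H=\{x\in\RR^d: |x|\leq3\}$. Identifying $\RR^d$ with $\CC^{d/2}$, we let $U$ be the generator of the circle action $x\mapsto e^{it}x$. It preserves $|x|$ and vanishes only at the origin.

\item \emph{Degree theory:} We use the following classical theorems of Hopf; see~\cite{Hirsch,Milnor}. A vector field on a compact manifold $G$ which points outward along the boundary has total index $\chi(G)$. Finitely many zeros of total index $0$ in a connected open set can be removed by a change supported in that set. A map of degree $0$ from a closed connected oriented $d$-manifold to $S^d$ is null-homotopic. The Gauss map of a closed hypersurface $\Sigma\subset\RR^{d+1}$ has degree $\chi(\Sigma)/2$.
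\end{enumerate}

\section{Affine planes with sides}\label{planes}

\subsection{Fans without two-dimensional cones}

\begin{pp}
Let $m=1$ or $m=3$. Consider the fan in $\RR^2$ consisting of $m$ equally spaced rays, one of which is the positive $z_1$-axis. The components of the complement of the rays are called \emph{sectors}.
\end{pp}

\begin{lemma}\label{theta}
There is a function $\theta:\RR^2\to[0,\infty)$, positively homogeneous of degree one, such that:
\begin{enumerate}
\item $\theta$ is smooth and positive on each sector, and in a conical neighbourhood of each ray it is the distance to that ray;
\item for each sector there is a sign $\sigma$ such that $\sigma\,d\theta$ is nowhere on that sector a negative multiple of $dz_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m=1$, take
\[
\theta=\bigl(z_2^2+z_1^2\,\psi(z_1/|z|)\bigr)^{1/2},
\]
where $\psi$ is smooth and nonincreasing, vanishes on $[0,1]$, and has $\psi(-1)>0$. Then $\del\theta/\del z_1\leq0$, and we take $\sigma=-1$.

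For $m=3$, let $b_1,b_2$ be the linear functions on a sector giving the distances to the lines through its two sides. Put
\[
\theta=\frac{b_1+b_2}{2}\left(1-\psi\Bigl(\frac{b_1-b_2}{b_1+b_2}\Bigr)\right),
\]
where now $\psi$ is smooth, even and convex, with $\psi(t)=|t|$ for $|t|\geq\frac12$. This function is positive and concave, and equals $\min(b_1,b_2)$ near the sides. It is therefore nondecreasing in $b_1$ and in $b_2$. So $d\theta$ lies in the cone spanned by $db_1$ and $db_2$, which does not contain both $dz_1$ and $-dz_1$.
\end{proof}

\subsection{Attaching the sides}

\begin{pp}
For large $t$, put $\ell(t)=1/\log\log t$. In terms of $q=\ell(t)$,
\begin{equation}\label{flat}
t\,\ell'(t)=-q^2e^{-1/q},\qquad \ell'(t)=-q^2e^{-1/q}\exp(-e^{1/q}).
\end{equation}
Both expressions extend smoothly by zero to $q\leq0$.

For each ray, choose Euclidean coordinates $(a,b)$ in which it is $\{b=0,\ a\geq0\}$. Far out along the ray, the region $\{\theta\leq1\}$ is the strip $|b|\leq1$. Fix a smooth positive function $\langle b\rangle$ equal to $|b|$ for $|b|\geq\frac12$, and use on the end of this strip the coordinates
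\[
b,\qquad q=\ell\bigl(a/\langle b\rangle\bigr)>0 .
\]
We enlarge this chart by adding the points with $|b|\leq1$ and $-1\leq q\leq0$. The segment $q=0$ is the side which the ray contributes in~\cite{GLPR}, with a different smooth structure in the normal direction. The points with $q<0$ form a collar beyond it.
\end{pp}

\begin{defn}
The \textbf{planar domain} $P_m$ is the region $\{\theta\leq1\}$, enlarged in this way along each of the $m$ rays.
\end{defn}

\begin{pp}
The surface $P_m$ is a compact disc with $2m$ corners. Its edges are alternately of two kinds: the \emph{outer edges} $q=-1$, one for each ray, and the \emph{gluing edges} $\theta=1$, one for each sector.

On a sector we use coordinates $y=\theta$ and $s$. Here $s$ is homogeneous of degree zero, maps the interval of directions diffeomorphically onto $(0,1)$, and equals $\ell(a/|b|)$ near the first side and $1-\ell(a/|b|)$ near the second. Setting $s=q$ and $s=1-q$ in the two collars, we obtain coordinates
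\[
(s,y)\in J\times[\tfrac12,1],\qquad J=[-1,2],
\]
near the whole gluing edge.
\end{pp}

\begin{prop}\label{planar}
The translations of $\RR^2$ extend to a smooth infinitesimal action on $P_m$ without fixed points. On the collars $q\leq0$ it is $X_v=v_b\,\del_b$, where $v_b=db(v)$. Near each gluing edge it is
\begin{equation}\label{polar}
X_v=w_v(s)\,\del_y+\frac1y\,k_v(s)\,\del_s ,
\end{equation}
where $w,k:J\to(\RR^2)^*$ are smooth and $w$ is nowhere zero. Outside $(0,1)$, $k$ vanishes and $w$ is locally constant. Moreover, $\sigma w$ is never a negative multiple of $dz_1$.
\end{prop}

\begin{proof}
In the coordinates $(b,q)$, with $t=a/\langle b\rangle$, translation by $v=(v_a,v_b)$ is
\[
v_b\,\del_b+\frac{v_a-v_b\,t\,\langle b\rangle'}{\langle b\rangle}\;\ell'(t)\,\del_q .
\]
By~\eqref{flat}, it extends smoothly to $q\leq0$ as $v_b\del_b$. The extended fields commute and have no common zero.

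On a sector, $w=d\theta$ and $k=\theta\,ds$ are homogeneous of degree zero, so they depend only on $s$. This gives~\eqref{polar}. The covector $w$ is nonzero since its value on $z$ is $\theta(z)>0$, and it equals $\pm db$ near each side. The remaining claims follow from the formula above and Lemma~\ref{theta}.
\end{proof}

\section{Riccati plugs}\label{plugs}

\subsection{The Riccati equation}

\begin{lemma}\label{commute}
Let $I$ be an interval or a circle, and let $w,k:I\to(\RR^2)^*$ be smooth maps for which the vector fields~\eqref{polar} commute. Let $Z$ be a $C^1$ vector field and $u$ a $C^1$ function on a manifold $N$, with $Zu=-u^2$. Then the vector fields
\[
X_v=w_v(s)\,Z+u\,k_v(s)\,\del_s
\]
on $I\times N$ commute. If $w$ and $Z$ are nowhere zero, they have no common zero.
\end{lemma}

\begin{proof}
Writing a dot for $d/ds$, and using $Zu=-u^2$, we find
\[
[X_1,X_2]=u\,(k_1\dot w_2-k_2\dot w_1)\,Z+u^2\,(k_1\dot k_2-k_2\dot k_1-w_1k_2+w_2k_1)\,\del_s .
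\]
The two expressions in parentheses depend only on $s$. They vanish, as the special case $Z=\del_y$, $u=1/y$ shows. The last claim follows by looking at the component along $N$.
\end{proof}

\begin{defn}\label{plugdef}
A \textbf{Riccati plug} is a vector field $Z$ and a function $u$, both of class $C^r$, on $H\times[1,4]$ with coordinates $(x,y)$, satisfying the following conditions.
\begin{enumerate}
\item $Z$ is nowhere zero and $Zu=-u^2$.
\item $u=1/y$ near $y=1$, and $u=0$ near $y=4$. For $|x|\geq2$, $u$ depends only on $y$.
\item There is a $C^r$ family $Z_\lambda$, $\lambda\in[0,1]$, of nowhere zero vector fields, starting at $Z$ and ending at $\del_y$. They all equal $\del_y$ on a fixed neighbourhood of $y=1$ and $y=4$. For $|x|\geq2$ they have the form
\[
Z_\lambda=f_\lambda(y)\,\del_y+g_\lambda(y)\,U,\qquad g_\lambda\geq0 .
\]
\end{enumerate}
Applying complex conjugation to $x$ replaces $U$ by $-U$. We call the result a plug of \textbf{sign} $-1$, and the original one a plug of sign $+1$.
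\end{defn}

\subsection{Construction of a plug}

\begin{pp}
Along an orbit of $Z$ on which $u>0$, the function $1/u$ measures time. So every orbit entering at $y=1$ must be trapped, and the difficulty is to keep the reciprocal of the elapsed time differentiable. We first trap the orbits with $|x|\geq1$ by a plug with circle symmetry. We then lead the remaining ball into a thin tube which wanders towards a torus.
\end{pp}

\begin{theorem}\label{plug}
Riccati plugs exist. They may be chosen so that $u$ and the family $Z_\lambda$ are smooth outside an embedded $d$-torus in the interior of $\{|x|\leq2\}\times[2,4]$.
\end{theorem}

\begin{proof}
\noindent\emph{Part 1: The region $1\leq y\leq2$.}
Let $E(t)=e^{-1/t}$ for $t>0$, and $E(t)=0$ otherwise. Let $\beta(y)\in[0,1]$ be a smooth function supported in $(1,2)$ and equal to $1$ near $y=\frac32$. Put
\[
f=1-\beta+\beta\,\bigl(E(1-|x|^2)+E(|y-\tfrac32|)\bigr),\qquad Z=f\,\del_y+\beta\,U .
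\]
The function $f\geq0$ vanishes exactly on $\{|x|\geq1,\ y=\frac32\}$, where $\beta U\neq0$. So $Z$ is nowhere zero, as is $(1-\lambda)Z+\lambda\del_y$ for $0\leq\lambda\leq1$. Define
\[
u(x,y)=\Bigl(1+\int_1^y\frac{dy'}{f(x,y')}\Bigr)^{-1},
\]
with $u=0$ where the integral diverges.

The function $f$ is tame in the sense of Definition~\ref{tamedef}. By Lemma~\ref{tame1}, $u$ is tame, hence smooth, with $du=0$ on its zero set. Since $Uu=0$, we have $Zu=-u^2$. Also $u=1/y$ near $y=1$, and both $f$ and $u$ depend only on $y$ when $|x|\geq1$. Finally, $u_1(x)=u(x,2)$ is a tame function supported in $|x|\leq1$.

\medskip
\noindent\emph{Part 2: The vector field on $2\leq y\leq4$.}
Put $Z=\del_y$ outside the box $D=\{|x|\leq2\}\times[2,4]$. Let $\cT=T^d\times[-2,2]$, the vector fields $W_0,W_1$ and the tube $\Psi$ be as in Lemma~\ref{tube}. Embed $\cT$ in the interior of $D$ as a tubular neighbourhood of a hypersurface, with the boundary component $\zeta=2$ facing outward. The central orbit of the tube enters $\cT$ through this component. Join the point $(0,2)\in\del D$ to the point of entry by an embedded arc $\gamma$ which starts vertically, continues smoothly into that orbit, and otherwise avoids $\cT$ and $\del D$.

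On $A=\del D\cup\gamma\cup\cT$, consider the nowhere zero vector field given by $\del_y$, the velocity of $\gamma$, and $W_0$, respectively. We claim that, as a map $A\to\RR^{d+1}\setminus\{0\}$, it is homotopic relative to $\del D$ to the constant $\del_y$. On $\cT$, the field $W_0$ is nowhere parallel to $\del_\zeta$, so it is homotopic to the Gauss map of $T^d$. This map has degree $\chi(T^d)/2=0$, so it is null-homotopic. The homotopy extends over $\gamma$ because $S^d$ is simply connected, which proves the claim.

By homotopy extension and smoothing, the field extends from $A$ to a smooth nowhere zero field on $D$. The extension equals $\del_y$ near $\del D$, and is homotopic to $\del_y$ through such fields. Now replace $W_0$ by $W_1$ inside $\cT$. The linear homotopy between $W_0$ and $W_1$ has no zeros, since both have $\del_\alpha$-component $1$.

The resulting field is of class $C^r$, and smooth off $T^d\times\{0\}$. Its orbit through $(0,2)$ follows $\gamma$ and then the centre of the tube. Hence there is a small closed ball $B_0$ about $0$ such that the orbits through $B_0\times\{2\}$ reach the cross-section $\Psi(\{4\}\times B)$, and the holonomy $B_0\to B$ is a smooth embedding. From then on, these orbits are the curves $t\mapsto\Psi(t,\xi)$.

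Choose a diffeomorphism $h$ of $\{|x|\leq2\}$ which is the identity near the boundary and sends $\{|x|\leq\frac32\}$ into $B_0$. Pull back the field, the homotopies and the embedding of $\cT$ by $h\times\mathrm{id}$, which preserves $\del_y$. This defines $Z$ on $D$, and now all orbits through $\{|x|\leq\frac32\}\times\{2\}$ enter the tube. Running the homotopies one after another, together with the one from Part~1, gives the family $Z_\lambda$.

\medskip
\noindent\emph{Part 3: The function on $2\leq y\leq4$.}
At the point reached from $(x,2)$ after time $\tau\geq0$, where $|x|\leq\frac32$, put
\[
u=\frac{u_1(x)}{1+\tau\,u_1(x)} ,
\]
and put $u=0$ at all other points. This is well defined, since an orbit crosses $y=2$ at most once. It continues the function of Part~1 smoothly, and it solves $Zu=-u^2$ along every orbit.

The forward orbit of $\{|x|\leq1\}\times\{2\}$ is the union of a compact set disjoint from the torus and a set $\Psi([4,\infty)\times B')$, with $B'\subset B$ compact. It is therefore closed in the complement of the torus. Thus $u$ is smooth off the torus, and vanishes near $y=4$ and for $|x|\geq2$.

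By Lemma~\ref{tame2}, the function $u_2(\xi)=u(\Psi(4,\xi))$ is tame, and all derivatives of
\[
u(\Psi(t,\xi))=\frac{u_2(\xi)}{1+(t-4)\,u_2(\xi)}
\]
are $O(t^{-c})$ for every $c<1$. Lemma~\ref{tube}(3) now shows that $u$ is of class $C^r$ near the torus as well.
\end{proof}

\begin{example}
The plug already gives an action without fixed points on $S^2\times S^d$, whose Euler characteristic is $4$. Since the plug does not depend on $|x|$ near $\del H$, it doubles to a pair $(Z,u)$ on $S^d\times[1,4]$. In polar coordinates $(y,\varphi)$, the translations of the plane have the form~\eqref{polar}. By Lemma~\ref{commute}, the translations on $\{|z|\leq1\}\times S^d$ extend over $S^1\times S^d\times[1,4]$ as
\[
X_1=\cos\varphi\;Z-u\sin\varphi\;\del_\varphi,\qquad
X_2=\sin\varphi\;Z+u\cos\varphi\;\del_\varphi .
\]
Near $y=4$ these fields are $\cos\varphi\,\del_y$ and $\sin\varphi\,\del_y$. We may therefore weld along $y=4$ to a second copy carrying $-X_1$ and $-X_2$. The result is a pair of commuting $C^{d-1}$ vector fields on $S^2\times S^d$ with no common zero.
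\end{example}

\section{Welding}\label{welding}

\begin{pp}
To treat arbitrary manifolds, we need pieces on whose boundary one of the two vector fields vanishes. Let $Q_m$ be the sphere with $m$ open discs removed, and put $G_m=Q_m\times H$. Then $G_m$ embeds in $\RR^2\times\RR^d=\RR^n$ with connected complement, and
\[
\chi(G_1)=1,\qquad \chi(G_3)=-1 .
\]
\end{pp}

\begin{prop}\label{block}
For $m=1$ and $m=3$, there is an infinitesimal action of class $C^r$ on $G_m$ without fixed points, with the following behaviour near $\del G_m$: the field $X_2$ vanishes, and $X_1$ is smooth, nowhere zero, and tangent to each face of the boundary. The action is smooth outside a finite union of compact hypersurfaces with boundary.
\end{prop}

\begin{proof}
\noindent\emph{Part 1: Closing the sectors.}
Give $P_m\times H$ the action of Proposition~\ref{planar} on the first factor. To each gluing edge times $H$, attach a copy of $J\times H\times[1,4]$ along $y=1$. In it, use a Riccati plug whose sign is the sign $\sigma$ of the sector. Choose a smooth function $\lambda:J\to[0,1]$ which vanishes near $[0,1]$ and equals $1$ near $\del J$, and put
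\[
X_v=w_v(s)\,Z_{\lambda(s)}+u\,k_v(s)\,\del_s .
\]
Near $y=1$ this is~\eqref{polar}, so the fields match. For $s$ near $[0,1]$ they commute by Lemma~\ref{commute}. For $s\notin[0,1]$ they are locally constant multiples of the single field $Z_{\lambda(s)}$, so they commute there too. There is no fixed point, and near $y=4$ we have $X_v=w_v(s)\del_y$.

\medskip
\noindent\emph{Part 2: Doubling.}
Make a second copy of this manifold, with plugs of the opposite signs, and give it the fields $-X_v$. Weld the two copies along the faces $y=4$. The welding reverses $\del_y$, so the fields again match. The double of a $2m$-gon along alternate edges is $Q_m$, and we have obtained an infinitesimal action on $G_m$ without fixed points.

\medskip
\noindent\emph{Part 3: The face $\del Q_m\times H$.}
Each boundary circle of $Q_m$ corresponds to a ray. It has a collar with coordinate $q$, equal to $s$ or $1-s$ in the attached pieces. For $q$ near $-1$ the action is $X_v=v_b\,V$, where $V$ is a smooth nowhere zero field on $Q_m$ tangent to the circles $q=\mathrm{const}$. In this collar, replace the covector $db$ by a smooth path of nonzero covectors, parametrized by $q$, which starts at $db$ and equals $dz_1$ near the boundary. The fields still commute, because $Vq=0$. Now $X_1=V$ and $X_2=0$ near $\del Q_m\times H$.

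\medskip
\noindent\emph{Part 4: The face $Q_m\times\del H$.}
For $|x|\geq2$, Definition~\ref{plugdef} shows that
\[
X_v=\bar X_v+c_v\,U,
\]
where $\bar X_v$ is a vector field on $Q_m$ and $c$ is a function from $Q_m$ to $(\RR^2)^*$. In particular, $X_v$ commutes with $U$ and preserves $|x|$. In the attached pieces of both copies we have $c=g_{\lambda(s)}(y)\,\sigma w(s)$, by our choice of signs, and elsewhere $c=0$. By Proposition~\ref{planar}, $c$ is never a negative multiple of $dz_1$.

Let $\mu=\mu(|x|)\in[0,1]$ be smooth, equal to $0$ for $|x|\leq2$ and to $1$ near $|x|=3$. Replace $X_v$ by
\[
(1-\mu)\,X_v+\mu\,v_1\,U .
\]
These fields commute, since $\mu$ is preserved by $X_v$ and by $U$. At a common zero with $\mu>0$, the $U$-component would give $(1-\mu)c+\mu\,dz_1=0$, which is impossible. Hence there is still no fixed point.

The field $X_2$ now vanishes near the whole boundary. The field $X_1$ equals $U$ near $Q_m\times\del H$, and equals $(1-\mu)V+\mu U$ near $\del Q_m\times H$. It is thus nowhere zero and tangent to the faces. By Theorem~\ref{plug}, the action is smooth outside $2m$ copies of $J\times T^d$.
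\end{proof}

\begin{corollary}\label{index}
The total index of $X_1$ on $G_m$ is $2-m$.
\end{corollary}

\begin{proof}
Let $\nu$ be a vector field pointing strictly outward across each face. Since $X_1$ is nonzero and tangent to the faces, the linear homotopy from $X_1$ to $\nu$ has no zero on $\del G_m$. The index is therefore $\chi(G_m)$.
\end{proof}

\section{Actions without fixed points}\label{actions}

\begin{theorem}\label{main}
Let $M$ be a closed manifold of even dimension $n\geq4$. There are vector fields $X_1,X_2$ of class $C^{n-3}$ on $M$ such that:
\begin{enumerate}
\item $[X_1,X_2]=0$, and $X_1,X_2$ have no common zero;
\item $X_1$ and $X_2$ are smooth outside a finite union of compact hypersurfaces with boundary.
\end{enumerate}
In particular, $\RR^2$ has an action of class $C^{n-3}$ on $M$ without fixed points.
\end{theorem}

\begin{proof}
We may assume that $M$ is connected. In a coordinate ball, embed $|\chi(M)|$ disjoint copies of $G_1$ if $\chi(M)\geq0$, and of $G_3$ otherwise. Let $G$ be their union, so that $M\setminus G$ is connected. On $G$, take the fields of Proposition~\ref{block}.

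Extend $X_2$ by zero. Extend $X_1$ smoothly over $M\setminus G$ with finitely many zeros there. By Corollary~\ref{index}, the total index of $X_1$ on $G$ is $\chi(M)$. So the zeros in $M\setminus G$ have total index $0$, and we remove them by a change supported in $M\setminus G$.

The two fields commute on $G$, and also outside $G$, where $X_2=0$. They have no common zero on $G$, and $X_1$ has no zero outside $G$.
\end{proof}

\begin{corollary}\label{local}
For every $n\geq4$, now of either parity, there are commuting $C^1$ vector fields $X_1,X_2$ on $\RR^n$ with no common zero, such that the zero set of $X_1$ is compact and has index $1$.
\end{corollary}

\begin{proof}
For even $n$, embed $G_1$ in $\RR^n$ as a product of two round balls. The closure of its complement retracts onto $\del G_1$, so $X_1$ extends without new zeros. Extend $X_2$ by zero. For odd $n$, take the fields just obtained on $\RR^{n-1}$ and use $X_1+t\,\del_t$ and $X_2$ on $\RR^{n-1}\times\RR$.
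\end{proof}

\begin{remark}
The dimension limits the differentiability for the following reason. In the tube, $u$ has size $1/t$ at time $t$. If the radius of the tube is $t^{-\varepsilon}$, our estimates for $r$ derivatives require $r\varepsilon<1$. On the other hand, the tube has finite volume, which requires $d\varepsilon>1$. So this construction does not give a $C^\infty$ example.
\end{remark}

\appendix
\section{Appendix}

\subsection{Tame functions}

\begin{defn}\label{tamedef}
A continuous function $f\geq0$ on a compact domain is \textbf{tame} if it is smooth where it is positive and satisfies there, for each multi-index $I$ and each $\eta>0$, an estimate
\begin{equation}\label{tameest}
|\del^If|\leq C_{I,\eta}\,f^{1-\eta}.
\end{equation}
\end{defn}

\begin{pp}
All derivatives of a tame function tend to zero at its zero set. By the mean value theorem and induction, a tame function is therefore smooth, and all its derivatives vanish on its zero set. Tameness is a local property, invariant under diffeomorphisms and preserved by sums. Positive smooth functions are tame, and so is $E\circ g$ for any smooth function $g$, where $E$ is as in the proof of Theorem~\ref{plug}. Note that $E(|t|)=E(t)+E(-t)$. These remarks show that the function $f$ in that proof is tame.

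For a bounded positive function $f$, the chain rule shows that the estimates~\eqref{tameest}, taken for all $I$ and $\eta$, are equivalent to the estimates
\begin{equation}\label{recip}
|\del^I(1/f)|\leq C'_{I,\eta}\,(1/f)^{1+\eta},
\end{equation}
taken for all $I$ and $\eta$.
\end{pp}

\begin{lemma}\label{tame1}
Let $f$ be tame on $H\times[1,2]$, with $f=1$ near $y=1$, and put
\[
\rho(x,y)=1+\int_1^y\frac{dy'}{f(x,y')}\in[1,\infty].
\]
Then $u=1/\rho$ is tame.
\end{lemma}

\begin{proof}
Let $f_0=f_0(x,y)$ be the minimum of $f$ on the segment $\{x\}\times[1,y]$. It is continuous and at most $1$. Fix $0<\eta<1$, and suppose that $0<f_0<\frac12$. Since $|\del_yf|\leq Cf^{1-\eta}$ and $f(x,1)=1$, the segment contains an interval of length at least $cf_0^{\eta}$, ending at a minimum point, on which $f\leq2f_0$. Hence
\begin{equation}\label{lower}
\rho\geq c'f_0^{\,\eta-1}.
\end{equation}
After decreasing $c'$, this holds whenever $f_0>0$. If $f_0=0$, then $\rho=\infty$, because $f$ is Lipschitz. It follows that $u$ is continuous, and smooth where it is positive.

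By~\eqref{recip}, on the segment we have $|\del^I(1/f)|\leq Cf_0^{-\eta}/f$. So the derivatives of $\rho$ in $x$ alone are bounded by $Cf_0^{-\eta}\rho$, and those involving $y$ are bounded by $Cf_0^{-1-\eta}$. By~\eqref{lower}, all of them are bounded by $C\rho^{(1+\eta)/(1-\eta)}$. As $\eta$ is arbitrary, $u$ satisfies~\eqref{recip}.
\end{proof}

\begin{lemma}\label{tame2}
Let $f$ be a tame function of $\xi$.
\begin{enumerate}
\item If $\tau(\xi)\geq0$ is smooth, then $f/(1+\tau f)$ is tame.
\item For every $c<1$, each derivative in $(t,\xi)$ of $f(\xi)/(1+tf(\xi))$ is $O(t^{-c})$ as $t\to\infty$, uniformly in $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Where $f>0$, the reciprocals of the two functions are $1/f+\tau$ and $1/f+t$. They satisfy~\eqref{recip}, uniformly in $t\geq0$, because $1/f$ does. So both functions satisfy~\eqref{tameest}. The second function is at most $1/t$, which gives (2).
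\end{proof}

\subsection{A wandering tube}

\begin{pp}
Let $\cT=T^d\times[-2,2]$, with coordinates $\alpha\in\RR/\ZZ$, $p\in\RR^{d-1}/\ZZ^{d-1}$ and $\zeta\in[-2,2]$. By a theorem of Perron~\cite[Chapter~II, \S4]{Schmidt}, there are $\omega\in\RR^{d-1}$ and $c_0>0$ such that
\begin{equation}\label{bad}
\operatorname{dist}(j\omega,\ZZ^{d-1})\geq c_0\,j^{-1/(d-1)}\qquad\text{for all integers } j\geq1 .
\end{equation}
Define the smooth vector field
\[
W_0=\del_\alpha+\omega\cdot\del_p-\tfrac1d\,\zeta^{d+1}\del_\zeta .
\]
\end{pp}

\begin{lemma}\label{tube}
There are a $C^r$ vector field $W_1$ on $\cT$, an open ball $B\subset\RR^d$ about $0$, and a smooth embedding $\Psi:[3,\infty)\times B\to\{\zeta>0\}$ with the following properties.
\begin{enumerate}
\item $W_1$ has $\del_\alpha$-component $1$, equals $W_0$ near $\del\cT$, and is smooth for $\zeta\neq0$.
\item $W_1=\Psi_*\del_t$ on the image of $\Psi$, and $\zeta(\Psi(t,\xi))$ is comparable to $t^{-1/d}$. The orbit through $\Psi(3,0)$ is an orbit of both $W_0$ and $W_1$, and enters $\cT$ through $\zeta=2$.
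\item Let $g(t,\xi)$ be smooth and vanish for $\xi$ outside a compact subset of $B$. Suppose that $g$ and all its derivatives are $O(t^{-c})$, for some $c>1-1/d^2$. Then $g\circ\Psi^{-1}$, extended by zero, is of class $C^r$ near $\zeta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\delta=1/d$ and $\varepsilon=(d+1)/d^2$, so that
\[
\varepsilon-\delta=1/d^2,\qquad r\varepsilon=(d-1)\varepsilon=1-1/d^2 .
\]
Let $c_1=1-2^{-\delta}$, and choose $\kappa>0$ with $2\kappa<\min(c_0,c_1)$. For $t\geq1$ and $\xi=(\xi',\xi'')\in\RR^{d-1}\times\RR$ with $|\xi|<\kappa$, define
\[
\Psi(t,\xi)=\bigl(t,\ t\omega+t^{-\varepsilon}\xi',\ t^{-\delta}+t^{-\varepsilon}\xi''\bigr).
\]
This is a local diffeomorphism, and its last coordinate lies between $(1-\kappa)t^{-\delta}$ and $(1+\kappa)t^{-\delta}$.

\medskip
\noindent\emph{Injectivity.}
For fixed $t$ the map is injective, as $\kappa<\frac12$. Suppose that it takes the same value at two different times. These are $t$ and $t+j$ for an integer $j\geq1$, and
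\[
\operatorname{dist}(j\omega,\ZZ^{d-1})\leq2\kappa t^{-\varepsilon},\qquad
t^{-\delta}-(t+j)^{-\delta}\leq2\kappa t^{-\varepsilon}.
\]
The first inequality and~\eqref{bad} give $j\geq t^{(d-1)\varepsilon}$, that is, $j/t\geq t^{\delta-\varepsilon}$. By concavity, $1-(1+e)^{-\delta}\geq c_1e$ for $0\leq e\leq1$. Taking $e=t^{\delta-\varepsilon}$, we obtain
\[
t^{-\delta}-(t+j)^{-\delta}\geq c_1t^{-\varepsilon},
\]
which contradicts the second inequality.

\medskip
\noindent\emph{Estimates.}
On the image of $\Psi$, the function $t$ is locally the coordinate $\alpha$, while
\[
\xi'=t^\varepsilon(p-t\omega),\qquad \xi''=t^\varepsilon(\zeta-t^{-\delta}).
\]
Hence every derivative of $\xi$ with respect to $(\alpha,p,\zeta)$ is $O(t^\varepsilon)$. Let $g$ be as in (3), with $B$ replaced by the ball of radius $\kappa$. By the chain rule, the derivatives of $g\circ\Psi^{-1}$ of order at most $r$ are $O(t^{-c+r\varepsilon})$, and so tend to zero as $\zeta\to0$. For large $t$, the support of $g\circ\Psi^{-1}$ is closed in $\{\zeta\neq0\}$, so the extension by zero is smooth there. It is therefore of class $C^r$ across $\zeta=0$. This proves (3).

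\medskip
\noindent\emph{The vector field.}
The difference $\Psi_*\del_t-W_0$ has no $\del_\alpha$-component. Its components along $\del_p$ and $\del_\zeta$ are
\[
-\varepsilon t^{-1-\varepsilon}\xi'
\qquad\text{and}\qquad
-\varepsilon t^{-1-\varepsilon}\xi''+\delta t^{-1-\delta}\Bigl((1+t^{\delta-\varepsilon}\xi'')^{d+1}-1\Bigr).
\]
They vanish at $\xi=0$, and they and all their derivatives are $O(1/t)$. Choose a smooth cutoff $\psi(t,\xi)=\psi_1(t)\psi_2(\xi)$, supported in $\{t\geq2,\ |\xi|\leq\frac34\kappa\}$ and equal to $1$ on $\{t\geq3,\ |\xi|\leq\frac12\kappa\}$. Put
\[
W_1=W_0+\psi\,(\Psi_*\del_t-W_0),\qquad B=\{|\xi|<\tfrac12\kappa\}.
\]
By the estimates above, $W_1$ is of class $C^r$. It agrees with $W_0$ for $\zeta\leq0$, and also for $\zeta\geq1$, because $(1+\kappa)2^{-\delta}<1$. Finally, the curve $t\mapsto(t,t\omega,t^{-\delta})$, $t\geq2^{-d}$, is an orbit of both fields. It starts on $\zeta=2$ and passes through $\Psi(3,0)$. This proves (1) and (2).
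\end{proof}

\end{document}
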